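\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Qb{{\bar{\mathbb Q}}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\X{{\mathcal X}}
\def\M{{\mathbf A}}
\def\HH{{\mathfrak H}}
\def\g{{\mathfrak g}}
\def\p{{\mathfrak p}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}
\def\Sp{\mathrm{Sp}}
\def\Lie{\mathrm{Lie}}
\def\Zar{\mathrm{Zar}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[Quotients of jacobians]
{Abelian varieties over $\Q$ that are not quotients of small jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of results}

Let $\Qb$ be the algebraic closure of $\Q$ in $\C$. We denote by
$\M_d$ the moduli variety of principally polarized abelian
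varieties of dimension $d$ with symplectic level $3$ structure, by
$\pi:\HH_d\to\M_d(\C)$ its uniformization by the Siegel half-space,
and by $h_F$ the stable Faltings height.

Let $A$ be a non-zero abelian variety over a field of
characteristic zero. Over an algebraic closure, $A$ is a quotient
of the jacobian $J(C)$ of a smooth projective connected curve $C$
\cite{Matsusaka}. Let $\gamma(A)$ be the least genus of such a
curve. This number depends only on the geometric isogeny class of
$A$ and does not change under extensions of the ground field. We
have $\gamma(A)\ge\dim A$, with equality exactly when $A$ is
geometrically isogenous to a jacobian.

Pirola \cite{Pirola} proved that $\gamma(A)>g(g-1)/2$ for a very
general complex abelian variety of dimension $g\ge4$. The
exceptions lie in a countable union of subvarieties, so this gives
no example over a number field. For $g\ge 4$, examples over $\Qb$
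with $\gamma(A)>g$ were found by Chai--Oort \cite{CO} (assuming the
Andr\'e--Oort conjecture) and by Tsimerman \cite{Ts1}. Masser and
Zannier \cite{MZ} found such examples over fields of degree at most
$2^{16g^4}$. The best bound known to us is due to Tsimerman
\cite{Ts2}, who obtained $\gamma(A)\ge2g$ over $\Qb$. We show that
quadratic growth occurs over number fields, and indeed over $\Q$.

\begin{thm}\label{main}
For every $g\ge2$ there is a principally polarized abelian variety
$A$ of dimension $g$ over $\Q$ such that
$$\gamma(A)>\frac{g^2}{25000}.$$
If $g$ is even then $A$ may be chosen to be simple over $\Q$.
\end{thm}

In the families that we use, almost every member has this property.
Call a subset of $\Z^m$ \emph{negligible} if, for some $\kappa$, it
has $O(H^{m-1}(\log H)^{\kappa})$ points in the box $[-H,H]^m$.

\begin{thm}\label{count}
Let $K\subset\Qb$ be a number field, $m=3n$, and $S$ a dense open
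subset of affine $m$-space over $K$. Let $\A_1,\dots,\A_n$ be
principally polarized abelian surfaces over $S$ whose moduli are
algebraically independent, i.e., have transcendence degree $3n$.
Put $\A=\A_1\times_S\dots\times_S\A_n$. Then
$\gamma(\A_s)>n^2/5000$ for all $s\in\Z^m$ outside a negligible
set.
\end{thm}

\begin{rem}
We have not tried to optimize the constants, and Theorem \ref{main}
has content only for large $g$. The abelian varieties that we
construct are not absolutely simple.
\end{rem}

In Section \ref{generic} we bound $\gamma$ for the generic product
of abelian surfaces. Section \ref{heights} gives a height
inequality. In Section \ref{special} we deduce both theorems from a
specialization statement, whose proof occupies Section
\ref{proofspec}. Explicit families appear in Section
\ref{examples}.

\section{Curves on generic products of abelian surfaces}
\label{generic}

Let $T$ be a smooth connected complex variety with a morphism to
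$\M_2$, and let $\nu$ be a section of the induced abelian scheme. On
the universal cover of $T$ we write the fibers as
$\C^2/(\Z^2+\tau\Z^2)$ and represent $\nu$ by a holomorphic column
vector $z$, a \emph{logarithm} of $\nu$. The next lemma is an
instance of the argument of Green \cite{Green} and Voisin
\cite{Voisin} on normal functions with zero infinitesimal invariant.

\begin{lem}\label{torsion}
Suppose that $T\to\M_2$ is smooth, and that $c^{t}\,dz(\eta)=0$ for
all tangent vectors $\eta$ and all $c\in\C^2$ with
$d\tau(\eta)c=0$. Then $\nu$ is torsion.
\end{lem}

\begin{proof}
By hypothesis, at each point $dz=\delta(d\tau)$ for a linear map
$\delta$ from symmetric matrices to $\C^2$ such that
$\delta(vv^t)\in\C v$ for all $v$. A quadratic map that is
everywhere proportional to $v$ equals $v$ times a linear form. So
$dz=d\tau\cdot b$ for a unique holomorphic vector $b$.
Differentiation gives
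$$d\tau(\eta)\,db(\eta')=d\tau(\eta')\,db(\eta).$$
Let $d\tau(\eta')=v'v'^t$, where $v'=0$ is allowed. Taking
$d\tau(\eta)=vv^t$ with $v\notin\C v'$, we get $v^t\,db(\eta')=0$,
whence $db(\eta')=0$. Such vectors $\eta'$ span the tangent space,
so $b$ is constant, and so is $a=z-\tau b$.

Thus $z$ is the image of a flat section $\beta=(a,b)$ of the first
homology with complex coefficients. This section is unique, because
$\tau$ fills an open set. Continuation along a loop changes $z$ by a
period, so $(\sigma-1)\beta$ is integral for every monodromy
operator $\sigma$. Since $T\to\M_2$ is dominant, the monodromy group
has finite index in $\Sp_4(\Z)$ and contains an element without
eigenvalue $1$. Therefore $\beta$ is rational.
\end{proof}

Now let $T$ be \'etale over $\M_2^n$. It has local coordinates
$\tau_1,\dots,\tau_n$, and its tangent space splits accordingly as
$T_1\oplus\dots\oplus T_n$. For $c=(c',c'')^t\in\C^2$ put
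$\xi(c)=vv^t$, where $v=(-c'',c')^t$. If $c\ne0$ then $\xi(c)$ spans
the symmetric matrices that kill $c$. Given
$\mathbf c=(c_1,\dots,c_n)\in(\C^2)^n$, let $\partial_j$ be the
derivative in the direction $\xi(c_j)\in T_j$. For each $i$ let
$\nu_i$ be a section of the $i$-th abelian surface, with logarithm
$z_i$. Consider the $n\times n$ matrix
$$M(t,\mathbf c)=\big(c_i^t\,\partial_jz_i\big)_{i,j}.$$
It does not depend on the choice of logarithms, because
$c_i^t\,\partial_j\tau_i=0$ for all $i,j$.

\begin{lem}\label{rank}
If $\rho$ is the generic rank of $M(t,\mathbf c)$ then at most
$4\rho$ of the sections $\nu_j$ are non-torsion.
\end{lem}

\begin{proof}
Choose a set $I$ of $\rho$ rows and a set $J$ of $\rho$ columns whose
minor does not vanish identically. Let $O$ be the complement of
$I\cup J$. Consider the morphism on $T$ that records the moduli of
the surfaces indexed by $I\cup J$ together with the points $\nu_i$,
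$i\in I$. Shrinking $T$, we may assume that it has constant rank.
The tangent space to a fiber $F$ is cut out in
$\bigoplus_{l\in O}T_l$ by the $2\rho$ linear equations $dz_i=0$,
$i\in I$. If it does not project onto $T_j$ then some non-zero
combination of these equations involves $T_j$ only. This can happen
for at most $2\rho$ indices $j\in O$. After shrinking $T$ again, we
have at least $n-4\rho$ indices $j\in O$ such that every $F$ is
smooth over the $j$-th copy of $\M_2$. We prove that $\nu_j$ is
torsion for such $j$.

Fix a general $t$, and fix the $c_l$ with $l\in I\cup J$ so that the
chosen minor is non-zero. For every choice of the other $c_l$, the
$j$-th row of $M$ is a combination of the rows in $I$. The
coefficients $a_i$ are determined by the columns in $J$, so they
depend only on $c_j$. Hence the linear form
$$c_j^t\,dz_j-\sum_{i\in I}a_i\,c_i^t\,dz_i$$
vanishes on $\xi(c_j)\in T_j$. For $l\in O\setminus\{j\}$ it
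vanishes on all $\xi(c_l)\in T_l$, and therefore on $T_l$. It
follows that $c_j^t\,dz_j(\eta)=0$ whenever $\eta$ is tangent to $F$
and $d\tau_j(\eta)c_j=0$. By continuity this holds at every $t$. By
Lemma \ref{torsion}, $\nu_j$ is torsion on every component of every
fiber. So $T$ is the union of the countably many closed subsets
$\{N\nu_j=0\}$, and coincides with one of them.
\end{proof}

\begin{thm}\label{genus}
Let $k\supset\C$ be an algebraically closed field, and let
$A_1,\dots,A_n$ be principally polarized abelian surfaces over $k$
whose moduli are algebraically independent over $\C$. Let $C$ be a
smooth projective connected curve of genus $\gamma$ over $k$ with
non-constant maps $f_j:C\to A_j$ for all $j$. Then
$$\gamma-1\ge n^2/5000.$$
\end{thm}

\begin{proof}
We use induction on $\gamma$. The $A_j$ are simple and pairwise
non-isogenous, so $\gamma\ge2n$ and we may assume that $n>5000$. By
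specialization we may also assume that $k$ is an algebraic closure
of $\C(\M_2^n)$. Call an irreducible curve on $C\times C$
\emph{negative} if its self-intersection is negative. There are at
most countably many negative curves. The diagonal $\Delta$ is one of
them, and none is a fiber of a projection.

\emph{Step 1.} Suppose that there are a negative curve
$\Gamma\ne\Delta$, an integer $N\ge1$ and a set $J$ of at least
$3n/4$ indices such that $Nf_j(x)=Nf_j(y)$ for all $(x,y)\in\Gamma$
and $j\in J$. Then $(Nf_j)_{j\in J}$ has degree at least $2$ onto its
image. The normalization of the image has genus $\gamma'\ge2$, and
the Hurwitz formula and induction give
$$\gamma-1\ge2(\gamma'-1)\ge2(3n/4)^2/5000>n^2/5000.$$
So we may assume that no such $\Gamma$ exists.

\emph{Step 2.} The field $k$ is uncountable and the torsion points
are countable. Hence each negative $\Gamma\ne\Delta$ has a $k$-point
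$(x,y)$ for which more than $n/4$ of the points $f_j(x)-f_j(y)$ are
non-torsion. Choose one such point on each $\Gamma$, and one more
point of $C\times C$ with the same property. Spread out $C$ and the
$f_j$ over some $T$ that is \'etale over $\M_2^n$. Each chosen point
defines sections $\nu_j=f_j(x)-f_j(y)$ over a variety that is
\'etale over $T$. By Lemma \ref{rank}, the corresponding matrix $M$
has generic rank at least $r+2$, where
$$r=\lfloor n/16\rfloor-1.$$

Fix very general $t\in T(\C)$ and $\mathbf c$. A negative curve on
$C_t\times C_t$ is isolated in the Hilbert scheme of that surface.
Since $t$ is very general, it lies on a component of the relative
Hilbert scheme that dominates $T$. So it is a specialization of a
negative curve on $C\times C$. We may also assume that all the chosen
points specialize at $t$, that their matrices have generic rank at
$(t,\mathbf c)$, and that the surfaces $A_{j,t}$ are simple and
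pairwise non-isogenous.

\emph{Step 3.} We build two canonical divisors on $C_t\times C_t$.
The construction is a two-variable version of the adjoint forms of
Collino and Pirola \cite{CP}. Let $(x,\tau_1,\dots,\tau_n)$ be local
coordinates on the total space of the family of curves, and let
$z_i$ be a local logarithm of $f_i$. On $C_t$ define vectors in
$\C^n$ by
$$a(x)=\big(c_i^t\,\partial z_i/\partial x\big)_i,\qquad
m_j(x)=\big(c_i^t\,\partial_jz_i\big)_i.$$
They do not depend on the logarithms. Under a change of the
coordinate $x$, the vector $a$ transforms as a differential and each
$m_j$ changes by a multiple of $a$. Therefore
$$\theta_0=a(x)\wedge a(y),\qquad
\theta_J=a(x)\wedge a(y)\wedge\bigwedge_{j\in J}\big(m_j(x)-m_j(y)\big)
\quad(|J|=r)$$
are global holomorphic $2$-forms on $C_t\times C_t$ with values in
exterior powers of $\C^n$. The entries of $a(x)\,dx$ are linearly
independent differentials, so $\theta_0\ne0$.

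At a chosen point, take coordinates in which its two sections are
given by $x=0$ and $y=0$. The vectors $m_j(0)-m_j(0)$, computed at
the first and the second section respectively, are then the columns
of $M(t,\mathbf c)$. So near this point the vectors $m_j(x)-m_j(y)$
have rank at least $r+2$, and hence rank at least $r$ modulo any
plane. In particular some $\theta_J$ is non-zero.

Let $\Theta_0$ be a very general linear combination of the
coordinates of $\theta_0$, and $\Theta$ a very general linear
combination of the coordinates of all the $\theta_J$. Near a general
point of a negative curve $\Gamma\ne\Delta$, the form $\theta_0$ is
a power of a local equation of $\Gamma$ times a nowhere vanishing
decomposable bivector. By the rank estimate, $\Theta$ and $\Theta_0$
vanish to the same order along $\Gamma$. Near $\Delta$ we use the same
coordinate on both factors. Then every $m_j(x)-m_j(y)$ vanishes on
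$\Delta$, so the order of $\Theta$ along $\Delta$ exceeds that of
$\Theta_0$ by some $r'\ge r$.

\emph{Step 4.} Remove all negative components from the divisors of
$\Theta_0$ and $\Theta$. We obtain nef divisors $D_0$ and $D$ with
$$D_0-D\sim r'\Delta.$$
Both have degree at most $2\gamma-2$ on the fibers $F_1,F_2$ of the
two projections. By the Hodge index theorem,
$$\|E\|^2=2(E\cdot F_1)(E\cdot F_2)-E^2$$
defines a seminorm on divisors. We have $\|\Delta\|^2=2\gamma$, and
$\|D_0\|^2,\|D\|^2\le2(2\gamma-2)^2$ by nefness. The triangle
inequality gives $r\sqrt\gamma\le4(\gamma-1)$. Since $n>5000$,
$$\gamma-1\ge\frac{r^2}{16}\ge\frac{(n-32)^2}{4096}>\frac{n^2}{5000}.
\qedhere$$
\end{proof}

\section{Heights of rigid fibers}
\label{heights}

Let $\X\to Z$ be a principally polarized abelian scheme over a
variety over $\Qb$. If $B\subset\X_z$ is an abelian subvariety then
$\deg B$ denotes the Euler characteristic of the induced
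polarization.

\begin{defn}
Trivialize $H_1(\X_{z'},\C)$ for $z'$ near $z$. The pair $(z,B)$ is
\emph{rigid} if $z$ is isolated in the set of $z'$ for which
$H^{-1,0}(B)\subset H^{-1,0}(\X_{z'})$.
\end{defn}

We derive a height bound from a big line bundle, as Habegger
\cite{Habegger} did for subvarieties of a fixed abelian variety.
Here the positivity comes from the Hodge bundle.

\begin{thm}\label{height}
There is a constant $c$ such that every rigid pair $(z,B)$ with
$z\in Z(\Qb)$ and $B\ne0$ satisfies
$$h_F(\X_z)\le c\,\max\{1,\ h_F(B),\ \log\deg B\}.$$
\end{thm}

\begin{proof}
Fix $\dim B$. The pair defines a point $y=(z,\Lie B)$ of a Grassmann
bundle of $\Lie\X$. By Noetherian induction, it suffices to take an
irreducible subvariety $Y$ of this bundle and to prove the bound for
the rigid points in a dense open subset of $Y$. We may therefore
shrink $Y$ and pass to finite \'etale covers. We may assume that $Y$
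is smooth, has positive dimension and contains a rigid point $y_0$.
By Gabber's lemma \cite[Sect. 1]{Deligne}, we may assume that $Y$ is
open in the generic fiber of a projective scheme over a ring of
integers, over which $\X$ extends to a semiabelian scheme. Let
$\omega$ be its bundle of invariant differentials. After a blow-up,
the tautological quotient of $\omega$ extends to a locally free
quotient $\mathcal Q$. Put $L=\det\mathcal Q$. Over $Y(\C)$ the
polarization gives metrics on $\omega$ and $L$.

Let $f$ be a section of an ample bundle that vanishes on the
boundary. We normalize it so that $\|f\|<1/3$ and remove its zeros
from $Y$. The metric on $\omega$ has logarithmic singularities
\cite{Faltings,Deligne}. Hence the metric on $L$ differs from a
continuous metric by a factor whose logarithm is
$O(\log\log\|f\|^{-1})$.

\emph{The bundle $L$ is big.} Near $y_0$ trivialize
$H=H_1(\X_y,\C)=H^{-1,0}_y\oplus F^0_y$. Let $u(y)\subset H^{-1,0}_y$
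be the tautological subspace. The bundles $F^0$ and $u\oplus F^0$ are
holomorphic subbundles of $H$, and $H^{-1,0}$ is antiholomorphic. So
for a tangent vector $\eta$ of type $(1,0)$, the derivatives
$du(\eta)$ and $du(\bar\eta)$ take values in $H^{-1,0}/u$ and in
$F^0$ respectively. The first is the second fundamental form of
$\mathcal Q^*\subset\Lie\X$. The second is the restriction of the
conjugate Kodaira--Spencer map. By Griffiths' curvature formulas, the
curvature of $L$ on $(\eta,\bar\eta)$ is a positive multiple of
$\|du(\eta)\|^2+\|du(\bar\eta)\|^2$. Thus it is semipositive on
$Y(\C)$, and positive wherever the real analytic map $u$ is an
immersion.

The fiber of $u$ through $y$ is the complex analytic set
$$\{y':\ u(y)\subset u(y')\oplus F^0_{y'},\quad
\overline{u(y)}\subset F^0_{y'}\}.$$
These sets belong to a holomorphic family parametrized by pairs of
subspaces of $H$. By rigidity, $y_0$ is isolated in its fiber. By
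semicontinuity of fiber dimension, $u$ has discrete fibers near
$y_0$, so it is an immersion somewhere. The growth estimate above
shows that the local weights of $L$ extend plurisubharmonically to a
resolution of the compactification. Now \cite[Th. 1.2]{Boucksom}
implies that $L$ is big.

\emph{Comparison of heights.} Let $h\ge2$ be an ample height, and let
$y=(z,\Lie B)$ be a point of $Y(\Qb)$. Over a number field where
$\X_z$ is semistable, the inclusion of $B$ extends to N\'eron models.
Hence the lattice $y^*\mathcal Q$ is contained in the lattice of
N\'eron differentials of $B$. On top forms of $B$, the Faltings norm
is a constant times $(\deg B)^{1/2}$ times the norm given by the
polarization. By concavity of the logarithm, the average of
$\log\log\|f\|^{-1}$ over the conjugates of $y$ is $O(\log h(y))$.
Therefore
$$h_L(y)\le h_F(B)+\tfrac12\log\deg B+O(\log h(y)).$$
Since $L$ is big, $h\le c'h_L+O(1)$ on a dense open subset. Finally,
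$h_F(\X_z)=O(h(y))$. These three inequalities give the result.
\end{proof}

\section{Specialization of homomorphisms}
\label{special}

We keep the notation of Theorem \ref{count}. Shrinking $S$, we assume
that its period map to $\HH_2^n$ is a local isomorphism. The integer
points outside $S$ form a negligible set.

\begin{rem}\label{endo}
The geometric generic fiber of $\A$ has endomorphism ring $\Z^n$. By
Masser's theorem \cite{Masser}, the integer points in $[-H,H]^m$
with $\End(\A_s)\ne\Z^n$ lie on a hypersurface of degree
$O((\log H)^\kappa)$, so they form a negligible set. If
$\End(\A_s)=\Z^n$ then the Hodge group of $\A_s$ is $\Sp_4^n$
\cite[Sects. 2 and 3]{MoZ}.
\end{rem}

Let $\X\to Z$ be an abelian scheme of relative dimension $d$ over a
variety over $\Qb$. Put $e=8nd$, which bounds the rank of
$\Hom(\A_s,\X_z)$.

\begin{defn}
Let $s\in S(\C)$ and $z\in Z(\C)$. Choose
$\varphi:\A_s^e\to\X_z$ whose components span
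$\Hom(\A_s,\X_z)\otimes\Q$. The pair $(s,z)$ is \emph{free} if the
scheme of homomorphisms $\A^e\to\X$ over $S\times Z$ has an
irreducible component that contains $(s,z,\varphi)$ and dominates
$S$.
\end{defn}

Near $(s,z,\varphi)$, the complex points of this scheme are the pairs
$(s',z')$ at which the flat transport of $\varphi$ is a morphism of
Hodge structures. So freeness does not depend on $\varphi$. It is
preserved by Galois conjugation over a common field of definition of
the two families.

We postpone the proof of the next statement to Section
\ref{proofspec}.

\begin{thm}\label{free}
There is a negligible set $\Sigma\subset\Z^m$ such that $(s,z)$ is
free for all $s\in\Z^m\setminus\Sigma$ and all $z\in Z(\C)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{count}]
For each $d$ with $2\le d\le n^2/5000$, apply Theorem \ref{free} to
the universal jacobian over the moduli variety of smooth curves of
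genus $d$ with level $3$ structure. Let $s$ lie outside the resulting
negligible sets. If $\A_s$ is a quotient of one of these jacobians
then it maps to that jacobian with finite kernel. By freeness, the
geometric generic fiber of $\A_\C$ also maps with finite kernel to
the jacobian of a smooth curve of genus $d$. This curve has a
non-constant map to each of the $n$ surfaces, contrary to Theorem
\ref{genus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $g=2n$, apply Theorem \ref{count} to the family of Example
\ref{weil}. For $g=2n+1$, multiply the resulting variety by an
elliptic curve over $\Q$; this does not decrease $\gamma$. If
$g\ge10$ then $n^2/5000\ge g^2/25000$. For $g<10$ the required
inequality follows from $\gamma(A)\ge g$.
\end{proof}

\section{Proof of Theorem \ref{free}}
\label{proofspec}

We follow the Pila--Zannier strategy. As in \cite{MZ}, its role is to
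bound a homomorphism by a power of $\log H$.

We use induction on $d$ and, for fixed $d$, on $\dim Z$. The case
$d=0$ is trivial. By induction we may replace $Z$ by a dense open
subset. We may also pass to a finite \'etale cover and change $\X$ by
an isogeny. If the theorem holds for a family then it holds for its
pullback under a smooth morphism. So we may assume that $Z$ is a
smooth irreducible locally closed subvariety of $\M_d$ and that $\X$
is the universal family. Put $\tilde Z=\pi^{-1}(Z)$.

Over a finite \'etale cover of $Z$, the family $\X$ is isogenous to
the product of the isotypic factors of its geometric generic fiber.
Let $\Sigma_0$ be a negligible set that contains the exceptions of
Remark \ref{endo} and those given by induction for all proper
subproducts of these factors. From now on $s\notin\Sigma_0$. If
$\A_s$ has no non-zero homomorphism to the fiber at $z$ of some
isotypic factor then $(s,z)$ is free.

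Let $\tau\in\HH_2^n$ and $w\in\HH_d$. We call a complex
$2d\times4ne$ matrix $\Phi$ \emph{Hodge at} $(\tau,w)$ if it maps
$(F^0_\tau)^e$ into $F^0_w$. This is an algebraic condition. For
integral $\Phi$ it says that $\Phi$ is the matrix of a homomorphism.
Let $Y_\Phi\subset\HH_2^n\times\tilde Z$ be the locus where $\Phi$ is
Hodge. We say that $\Phi$ \emph{deforms} at a point of $Y_\Phi$ if
every neighborhood of that point in $Y_\Phi$ projects to a subset of
$\HH_2^n$ with non-empty interior. This is a closed condition on the
point. A pair $(s,z)$ is free exactly when the matrix of $\varphi$
deforms at the corresponding pair of periods.

For integral $\Phi$ and fixed $\tau$, let $U\subset\HH_d$ be the set
of $w$ such that $\Phi$ is Hodge at $(\tau,w)$. It consists of the
complex structures with a prescribed restriction to the image of
$\Phi$. If non-empty, it is a totally geodesic complex submanifold.

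Each component of $\tilde Z$ has a generic Mumford--Tate group $G$
and lies in an orbit $X$ of $G(\R)^+$. A \emph{splitting} is a
decomposition $X=X_1\times X_2$ that comes from a decomposition
$\g=\g_1\oplus\g_2$ of $\g=\Lie\,G^{\mathrm{der}}$ into rational
ideals. There are finitely many splittings. Shrinking $Z$, we may
assume that for each of them the projection of the component of
$\tilde Z$ to $X_2$ has constant rank. We write $F$ for the fiber of
this projection through the point under consideration.

\begin{lem}\label{AS}
After a further shrinking of $Z$, every irreducible analytic germ
$W\subset\tilde Z$ lies in $X_1\times\{x_2\}$ for some splitting and
some $x_2$ such that
$$\dim X_1-\dim F\le\dim W^{\Zar}-\dim W.$$
\end{lem}

\begin{proof}
We lift $Z$ to the connected Shimura variety uniformized by $X$,
where it is Hodge generic. For an irreducible subvariety $T$, let
$\delta(T)$ be its codimension in the smallest weakly special
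subvariety that contains it. Let $T$ be the Zariski closure of the
image of $W$. The Ax--Schanuel theorem \cite{MPT} gives
$$\delta(T)\le\dim W^{\Zar}-\dim W.$$
Choose a maximal closed irreducible $T'\supset T$ in the closure of
$Z$ with $\delta(T')\le\delta(T)$. Then $T'$ is weakly optimal, i.e.,
every larger such subvariety has larger $\delta$. By \cite{DR} (see
also \cite[Th. 8.2]{Gao}), there are finitely many Shimura
subdomains $X'\subset X$ with splittings $X'=X_1\times X_2$ such
that the weakly special closure of every weakly optimal subvariety is
the image of some $X_1\times\{x_2\}$. Remove from $Z$ the images of
those $X'$ that differ from $X$. Then $X'=X$ for our $T'$, so
$\dim T'\le\dim F$ and $\delta(T')\ge\dim X_1-\dim F$.
\end{proof}

\begin{lem}\label{proper}
Let $\tau$ be a period of $\A_s$. Let $\Phi$ be integral and Hodge at
$(\tau,w)$, where $w\in\tilde Z$, and suppose that $\Phi$ has a
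non-zero component in every isotypic factor. Take a splitting with
$\dim X_1>0$, write $w=(x_1,x_2)$, and put
$U_1=U\cap(X_1\times\{x_2\})$. If
\begin{equation}\label{ineq}
\dim_w(F\cap U)\le\dim F+\dim U_1-\dim X_1
\end{equation}
then $\Phi$ deforms at $(\tau,w)$.
\end{lem}

\begin{proof}
Put $z=\pi(w)$ and $P=\Sp_4^n$. The Hodge group of
$\A_s\times\X_z$ is reductive and maps onto $P$. Since $P$ is
semisimple and simply connected, this map has a section with normal
image. We obtain a homomorphism $\lambda:P\to G^{\mathrm{der}}$ over
$\Q$ whose differential is a morphism of Hodge structures. Every
homomorphism $\A_s\to\X_z$ is equivariant on homology with respect to
$\lambda$.

Write $H_1(\X_z,\Q)=V_1\oplus V_2$, where $V_2$ is the space of
$\g_1$-invariants and $V_1$ is its orthogonal complement. Then
$V_1\ne0$. We claim that $\g_2$ kills $V_1$. Let $V'\subset V_1$ be a
simple $G$-module. By the hypothesis on $\Phi$, it contains a copy of
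$H_1(\A_{j,s},\Q)$ for some $j$. So the $j$-th factor $\p$ of
$\Lie P$ acts non-trivially on $V'$. The same is then true of the
projection of $\lambda(\p)$ to $\g_i$ for some $i\in\{1,2\}$. This
projection is defined over $\Q$, and the simple constituents of
$V'_\C$ are Galois conjugate, so it acts non-trivially on each of
them. Since $\p_\C$ is simple, $\g_i^{-1,1}$ acts non-trivially on
each constituent. A constituent is a tensor product of a
$\g_1$-module and a $\g_2$-module, and it has only two Hodge types.
Hence $\g_{3-i}^{-1,1}$ kills $V'_\C$. Every non-zero rational ideal
of $\g$ has a non-zero part of type $(-1,1)$, so $\g_{3-i}$ kills
$V'$. Therefore $i=1$, and the claim follows.

Thus the Hodge structure on $V_i$ depends only on the coordinate in
$X_i$. Write $\Phi=(\Phi_1,\Phi_2)$ accordingly. Then $U_1$ is
identified with the locus in $X_1$ where $\Phi_1$ is Hodge for
$\tau$. For $p\in P(\R)$, the locus where $\Phi_1$ is Hodge for
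$p\tau$ is $\lambda(p)U_1$.

The set $U_1$ is totally geodesic, hence smooth. Let $\psi$ be a
submersion to $\C^q$ that defines it near $x_1$. Let $X_2'$ be the
image in $X_2$ of a small neighborhood of $w$ in $\tilde Z$; it is a
manifold. Near $(w,1)$ consider the holomorphic map
$$\tilde Z\times P(\C)\to X_2'\times P(\C)\times\C^q,\qquad
(x_1',x_2',p)\mapsto\big(x_2',\,p,\,\psi(\lambda(p)^{-1}x_1')\big).$$
By \eqref{ineq}, its fiber at $(w,1)$ has the least possible
dimension. So the map is open there, by Remmert's theorem.

The space $V_2$ corresponds to a proper subproduct of the isotypic
factors. Since $s\notin\Sigma_0$, the matrix $\Phi_2$ deforms at
$(\tau,w)$. Let $\Phi_2$ be Hodge at a nearby point $(\tau',w')$ with
$w'\in\tilde Z$, and write $\tau'=p\tau$ with $p\in P(\R)$ near $1$.
By openness, there is $w''\in\tilde Z$ near $w$ that has the same
$X_2$-coordinate as $w'$ and whose $X_1$-coordinate lies in
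$\lambda(p)U_1$. Both $\Phi_1$ and $\Phi_2$ are Hodge at
$(\tau',w'')$. Hence $\Phi$ deforms.
\end{proof}

Now suppose that $s\notin\Sigma_0$ lies in $[-H,H]^m$, where
$H\ge3$, and that some pair $(s,z)$ is not free. We have to count
such $s$. The fiber over $s$ of the scheme of homomorphisms is defined
over $\Qb$, so its algebraic points are dense in the complex topology.
Since deforming is a closed condition, we may take $z\in Z(\Qb)$. Let
$\Phi$ be the matrix of $\varphi$ at periods $(\tau,w)$. It has a
non-zero component in every isotypic factor. Let $B\subset\X_z$ be the
image of $\varphi$.

\emph{Step 1: the pair $(z,B)$ is rigid.} Otherwise $\tilde Z\cap U$
has a local irreducible component $W$ of positive dimension at $w$.
Take the splitting given by Lemma \ref{AS}. We have $W\subset U_1$, so
$$\dim X_1-\dim F\le\dim U_1-\dim W.$$
Thus \eqref{ineq} holds at a general point of $W$. By Lemma
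\ref{proper}, $\Phi$ deforms at such points, and therefore at
$(\tau,w)$. This is a contradiction.

\emph{Step 2: the size of $\Phi$.} Enlarge $K$ so that $Z$ and $\X$
are defined over it, and put $D=[K(z):K]$. Below, constants depend
only on the two families. We apply the endomorphism estimates of
Masser and W\"ustholz \cite{MW} to $\A_s\times\X_z$ (see \cite{GR}
for a version that is explicit in the degree). They allow us to choose
$\varphi$ so that its components have Rosati norm at most
$$R=c_1\max\{D,\ \log H,\ h_F(\X_z)\}^{c_1}.$$
The restriction of $\varphi$ to a suitable product $B'$ of simple
factors of $\A_s^e$ is an isogeny onto $B$. The product of its degree
and $\deg B$ is $O(R^{2d})$. Since $h_F(B')=O(\log H)$, both $h_F(B)$
and $\log\deg B$ are $O(\log H+\log R)$. By Step 1 and Theorem
\ref{height}, the same bound holds for $h_F(\X_z)$. It follows that
$$h_F(\X_z)=O(\log H+\log D).$$

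Choose open semialgebraic sets $\mathcal F\subset\HH_2^n$ and
$\mathcal F'\subset\HH_d$ that are finite unions of translates of
Siegel sets and map onto the moduli varieties. The uniformizations
restricted to these sets are definable in $\R_{\mathrm{an},\exp}$
\cite{PS}. Take $\tau\in\mathcal F$, and for each conjugate
$z^\sigma$ of $z$ over $K$ take a period $w_\sigma\in\mathcal F'$. By
the matrix lemma \cite[Sect. 8]{MW2}, the entries of a reduced period
matrix are bounded by a constant times the product of the degree of
the field and $\max\{1,h_F\}$. Conjugation preserves Rosati norms.
Hence the matrices $\Phi_\sigma$ of the conjugates of $\varphi$ have
entries of absolute value at most
$$N=c_2(D\log H)^{c_2}.$$

\emph{Step 3: $D=O(\log H)$.} Consider the sets
$$\mathcal D_\tau=\{(\Psi,w'):\ \Psi\text{ real},\
w'\in\mathcal F'\cap\tilde Z,\ \Psi\text{ is Hodge at }(\tau,w')\},$$
which form a definable family. The points $(\Phi_\sigma,w_\sigma)$ lie
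in $\mathcal D_\tau$ and have $D$ distinct second coordinates. Put
$\epsilon=1/(2c_2)$. We use the counting theorem of Habegger and Pila
\cite[Cor. 7.2]{HP}, in the form given in \cite[Th. 9.1]{DR}. It
provides a constant $c_3$ such that, if $D>c_3N^\epsilon$, then
$\mathcal D_\tau$ contains a continuous definable path with the
following properties. The path starts at some
$(\Phi_\sigma,w_\sigma)$ and is analytic on the open interval; its
first coordinate is semialgebraic, and its second coordinate is
non-constant.

Suppose that there is such a path. Its first coordinate lies in a
complex algebraic set $\mathcal C$ of dimension at most $1$. Let $U$
be the Hodge locus of $\Phi_\sigma$ for our $\tau$. The pair
$(s,z^\sigma)$ is not free, so $w_\sigma$ is isolated in
$\tilde Z\cap U$ by Step 1. Hence the analytic set
$$\{(\Psi,w')\in\mathcal C\times\tilde Z:\
\Psi\text{ is Hodge at }(\tau,w')\}$$
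has dimension at most $1$ at $(\Phi_\sigma,w_\sigma)$. Since it
contains the path, one of its branches $\mathcal W$ at this point
projects onto a germ of a curve $W\subset\tilde Z$. Take the splitting
given by Lemma \ref{AS} for $W$. The Zariski closure of $\mathcal W$
is irreducible. Near $(\Phi_\sigma,w_\sigma)$ it lies in
$\mathcal C\times X_1\times\{x_2\}$, and its fiber over $\Phi_\sigma$
lies in $U_1$. So $\dim W^{\Zar}\le1+\dim U_1$, and Lemma \ref{AS}
gives
$$\dim X_1-\dim F\le\dim U_1.$$
This is \eqref{ineq} at $w_\sigma$. By Lemma \ref{proper} the pair
$(s,z^\sigma)$ is free, which is a contradiction.

Therefore $D\le c_3N^\epsilon$. This gives $D=O(\log H)$ and
$N=O((\log H)^{2c_2})$.

\emph{Step 4: counting.} For a real matrix $\Psi$, let $E_\Psi$ be the
set of $s'\in S(\C)\cap\R^m$ for which there is a point
$(\tau',w')\in Y_\Psi\cap(\mathcal F\times\mathcal F')$ such that
$\tau'$ is a period of $\A_{s'}$ and $\Psi$ does not deform at
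$(\tau',w')$. These sets form a definable family. A point where $\Psi$
does not deform lies only on components of $Y_\Psi$ whose projections
to $\HH_2^n$ have rank less than $m$. So $E_\Psi$ is contained in a
countable union of complex submanifolds of $\C^m$ of dimension less
than $m$. It therefore has measure zero in $\R^m$, and so
$\dim E_\Psi<m$. By uniform cell decomposition, $E_\Psi$ contains
$O(H^{m-1})$ integer points of $[-H,H]^m$, with a constant independent
of $\Psi$.

By Step 3, our point $s$ lies in $E_\Psi$ for an integral $\Psi$ with
entries $O((\log H)^{2c_2})$. The number of such matrices is bounded
by a constant times a power of $\log H$. Hence these points $s$ form a
negligible set. Its union with $\Sigma_0$ is the required set
$\Sigma$. \qed

\section{Examples}
\label{examples}

For $a,b,c$ distinct from each other and from $0,1$, let $J(a,b,c)$ be
the jacobian of the genus $2$ curve
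$$y^2=x(x-1)(x-a)(x-b)(x-c).$$
This family dominates the moduli space of principally polarized
abelian surfaces.

\begin{ex}
Theorem \ref{count} applies with $K=\Q$ to
$$\A=J(a_1,b_1,c_1)\times\dots\times J(a_n,b_n,c_n).$$
Thus, for all integer parameters outside a negligible set, no smooth
projective connected complex curve of genus at most $n^2/5000$ has a
non-constant map to each of the $n$ factors.
\end{ex}

\begin{ex}\label{weil}
Let $E$ be any number field of degree $n$, with an integral basis
$\theta_1,\dots,\theta_n$ and embeddings $\sigma_1,\dots,\sigma_n$
into $\Qb$. For $s\in\Z^{3n}$ put
$$a=\sum_is_i\theta_i,\qquad b=\sum_is_{n+i}\theta_i,\qquad
c=\sum_is_{2n+i}\theta_i.$$
Let $A_s$ be the Weil restriction of $J(a,b,c)$ from $E$ to $\Q$. It
is a principally polarized abelian variety of dimension $2n$ over
$\Q$, and over $\Qb$
$$A_s\cong\prod_{j=1}^nJ(\sigma_ja,\sigma_jb,\sigma_jc).$$
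The matrix $(\sigma_j\theta_i)$ is invertible. So, as functions of
$s$, the $n$ factors have algebraically independent moduli, and
Theorem \ref{count} applies with $K$ the Galois closure of $E$. By
that theorem and Remark \ref{endo}, for $s$ outside a negligible set
we have $\gamma(A_s)>n^2/5000$ and the geometric endomorphism ring of
$A_s$ is $\Z^n$. For such $s$, the abelian subvarieties of $A_s$ over
$\Qb$ are the subproducts. Since $\Gal(\Qb/\Q)$ permutes the factors
transitively, $A_s$ is simple over $\Q$.
\end{ex}

\end{document}
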